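\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dimH}{dim_H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\spt}{spt}
\newcommand{\R}{\mathbb R}
\newcommand{\hm}{\mathcal H}
\newcommand{\lm}{\mathcal L}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Projection theorem and geodesic flows]
{Besicovitch-Federer projection theorem without transversality and geodesic flows on hyperbolic manifolds}
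\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Besicovitch-Federer projection theorem for families of maps which need be neither transversal nor differentiable. In particular, we determine exactly which real analytic families of functions satisfy it. We also find the size of the union of the bounded complete geodesics in every hyperbolic $(d+1)$-manifold whose limit set lies in no proper subsphere. If the critical exponent $\delta$ exceeds $d/2$, the union has positive volume. Otherwise it has dimension $1+2\delta$ and zero Hausdorff measure in that dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\backslash\mathbb H^{d+1}$, $d\ge1$, be a complete hyperbolic manifold with non-elementary fundamental group. Denote by $\Omega\subset\R^d\cup\{\infty\}$ the limit set of $\Gamma$ and by $\delta$ the critical exponent of its Poincar\'e series. We study the set
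\[
C(M):=\{x\in M\mid x\text{ lies on a bounded complete geodesic}\}.
\]
We assume that $\Omega$ lies in no $(d-1)$-sphere, hyperplanes being counted as spheres. Nothing is lost by this: if $\Omega$ spans a $k$-sphere, then $C(M)$ lies in a totally geodesic submanifold of dimension $k+1$, which can take the place of $M$. Lebesgue measure, Hausdorff measure and Hausdorff dimension are denoted by $\lm^l$, $\hm^s$ and $\dimH$.

\begin{theorem}\label{geodesics}
For every $M$ as above,
\begin{itemize}
\item[-] $C(M)$ has positive volume if $\delta>d/2$, and
\item[-] $\dimH C(M)=1+2\delta$ and $\hm^{1+2\delta}(C(M))=0$ if $\delta\le d/2$.
\end{itemize}
\end{theorem}

Hovila, J\"arvenp\"a\"a, J\"arvenp\"a\"a and Ledrappier \cite[Theorem 1.1]{HJJL} treated the surfaces whose convex core is a pair of pants, with zero area in place of zero $\hm^{1+2\delta}$-measure. Theorem~\ref{geodesics} removes all restrictions on dimension and topology, and for $\delta<1/2$ it is sharper even for pairs of pants. The proof in \cite{HJJL} combines the dimension theorem of Ledrappier and Lindenstrauss \cite{LL} with a Besicovitch-Federer theorem for transversal families, \cite[Theorem 1.2]{HJJL}. We extend the latter as follows. (Regular and open families are introduced in Definition~\ref{regular}.)

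\begin{theorem}\label{main}
Let $E$ be a Borel subset of a complete separable metric space with $\hm^m(E)<\infty$, let $\Lambda\subset\R^l$ be open, and let $\{P_\la:E\to\R^m\}_{\la\in\Lambda}$ be a regular family. If $m\ge2$, assume also that the family is open. Then $E$ is purely $m$-unrectifiable if and only if $\lm^m(P_\la(E))=0$ for $\lm^l$-almost all $\la\in\Lambda$.
\end{theorem}

This contains \cite[Theorem 1.2]{HJJL}, see Lemma~\ref{transversal}. No derivatives are assumed, and $\la\mapsto P_\la(x)-P_\la(y)$ may have multiple zeros. For analytic families of functions we obtain a complete answer.

\begin{corollary}\label{analytic}
Let $U\subset\R^n$ be open, let $\Lambda$ be open and connected, and let $P:\Lambda\times U\to\R^m$ be real analytic. Assume either that $m=1$, or that $\Lambda\subset\mathbb C^k$, $\R^m=\mathbb C$ and $P$ is holomorphic in $\la$. Suppose that $U$ contains no analytic arc on which every $P_\la$ is constant. Then the conclusion of Theorem~\ref{main} holds for all Borel sets $E\subset U$ with $\hm^m(E)<\infty$. For $m=1$ the condition on arcs is also necessary.
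\end{corollary}

For example, consider planar circles whose centres and radii form a Borel set $E\subset\R^3$ of finite length. Applying the corollary locally to $P_t(a,b,r)=b\pm\sqrt{r^2-(t-a)^2}$, we see that their union has zero area if and only if $E$ is purely $1$-unrectifiable. For a fixed radius this is due to Simon and Taylor \cite{ST}. Slowly varying radii and self-similar sets of centres are treated in \cite{LMT}. Tasso \cite{T} has extended the projection theorem to general measures and to metric spaces, and quantitative non-linear versions appear in \cite{DT,LMT}. All these works rely on transversality.

We do not obtain a complete answer for analytic families when $m\ge2$. There openness cannot simply be dropped: the conclusion fails for the family describing geodesics in $\mathbb H^3$ (Remark~\ref{example}). The theorem of \cite{LL} also fails in higher dimensions \cite{JJL}. We therefore deduce Theorem~\ref{geodesics} from a projection theorem for a single map, Proposition~\ref{products}, in which the group supplies the missing parameters. Dimension results of this kind go back to Hochman and Shmerkin \cite{HS}, among others. Absolute continuity has recently been derived from effective equidistribution by Algom, Rodriguez Hertz and Wang \cite{ARW}, for convolutions on the line and planar projections, and by Jin and Sahlsten \cite{JS}, for self-similar measures. We use the same principle. Forcing zero Hausdorff measure by overlaps is an idea used for self-similar sets by Ero\u{g}lu \cite{E} and Farkas \cite{Fa}.

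Theorem~\ref{main} and Corollary~\ref{analytic} are proved in Section~\ref{projections}, and Theorem~\ref{geodesics} in Section~\ref{dynamics}.

\section{Projections}\label{projections}

Balls $B(x,r)$ are closed, $tB$ is the concentric dilate of $B$, and $\hm^s_\infty$ is Hausdorff content. We write $\lesssim$ and $\asymp$ for inequalities and equalities up to constant factors. For $x,y\in E$ and a ball $B\subset\Lambda$, set
\[
F_{x,y}(\la):=P_\la(x)-P_\la(y),\qquad \rho_B(x,y):=\sup_{\la\in B}|F_{x,y}(\la)|.
\]

\begin{definition}\label{regular}
The family $\{P_\la\}$ is \emph{regular} if there is $0<c<1$ such that for every ball $B=B(\la_0,h)$ with $h<c$ and $2B\subset\Lambda$:
\begin{itemize}
\item[(1)] $\rho_B$ is bi-Lipschitz equivalent to the metric of $E$, with constants which may depend on $B$;
\item[(2)] every $F_{x,y}$ is Lipschitz on $2B$ with constant $\rho_B(x,y)/(ch)$.
\end{itemize}
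It is \emph{open} if, in addition, $l\ge m$ and
\begin{itemize}
\item[(3)] whenever $x\ne y$, $|F_{x,y}(\la_0)|\le c\rho_B(x,y)$ and $|z|\le c\rho_B(x,y)$, we have $\hm^{l-m}_\infty(B\cap F_{x,y}^{-1}(z))\ge ch^{l-m}$.
\end{itemize}
\end{definition}

Note that (2) implies $\rho_{2B}\lesssim\rho_B$. By countable additivity, it is enough to verify the hypotheses of Theorem~\ref{main} locally in $\Lambda\times E$.

The transversal families of \cite[Definition 2.4]{HJJL} have, locally, the following properties: the maps $T=F_{x,y}/|x-y|$ are uniformly bounded together with their first two derivatives, and there is $C_T>0$ such that $|T(\la)|\le C_T$ implies $\det(DT(\la)DT(\la)^T)\ge C_T^2$.

\begin{lemma}\label{transversal}
Transversal families are locally regular and open.
\end{lemma}

\begin{proof}
Either $|T(\la_0)|>C_T$, or the $m$ singular values of $DT(\la_0)$ are $\asymp1$. In both cases $h\lesssim\sup_B|T|\lesssim1$ for small $h$, which gives (1) and (2). In (3), for small $c$, both $T(\la_0)$ and $z/|x-y|$ are $O(ch)$. If $k\in\ker DT(\la_0)$, $u\perp\ker DT(\la_0)$ and $|k|,|u|\le h/2$, then
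\[
T(\la_0+k+u)-z/|x-y|=DT(\la_0)u+O(ch).
\]
By Brouwer's theorem, for every $k$ this vanishes at some $u$. Thus the level set projects onto an $(l-m)$-ball of radius $h/2$.
\end{proof}

From now on the family is regular and $\mu:=\hm^m|_E$. We call a pair $(\la,x)$ \emph{$N$-good} if $F_{x,y}(\la)\ne0$ for all $y\in E\setminus\{x\}$ and
\begin{equation}\label{good}
\mu\{y\mid |F_{x,y}(\la)|<r\}\le Nr^m\quad\text{for all }r>0.
\end{equation}
Given $B=B(\la_0,h)$, we say that $y\ne x$ \emph{$\kappa$-crosses} $x$ if
\[
\hm_\infty^{l-m}(2B\cap F_{x,y}^{-1}(0))\ge\kappa h^{l-m}.
\]
The next lemma replaces the density theorem \cite[Theorem 18.5]{Ma} of the classical proof.

\begin{lemma}\label{flux}
Let $h<c/4$, $8B\subset\Lambda$ and $x\in E$. Let $T\subset\Lambda$ be a compact set meeting $B$ such that $(\la,x)$ is $N$-good for all $\la\in T$. Then for all $R,\kappa>0$,
\[
\mu\{y\mid\rho_B(x,y)\le R,\ y\text{ $\kappa$-crosses }x\}
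\lesssim N\kappa^{-1}R^mh^{-l}\lm^l(5B\setminus T).
\]
\end{lemma}

\begin{proof}
By the $5r$-covering theorem there are disjoint open balls with centres $\la_i\in2B\setminus T$ and radii $t_i=\dist(\la_i,T)$ such that the balls $B(\la_i,5t_i)$ cover $2B\setminus T$. Since $t_i\le3h$, we have $\sum t_i^l\lesssim\lm^l(5B\setminus T)$.

Let $Z_i$ be the set of those $y$ with $\rho_B(x,y)\le R$ for which $F_{x,y}$ has a zero in $2B\cap B(\la_i,5t_i)$. By (2), such $y$ satisfy $|F_{x,y}|\lesssim Rt_i/h$ at a point of $T$ nearest to $\la_i$. Hence $\mu(Z_i)\lesssim N(Rt_i/h)^m$.

If $y$ belongs to the set in the statement, then $F_{x,y}$ has no zeros in $T$, and so $\sum_{i:y\in Z_i}t_i^{l-m}\gtrsim\kappa h^{l-m}$. Integrating this in $y$ gives the claim.
\end{proof}

The ``if''-part of Theorem~\ref{main} is the following lemma.

\begin{lemma}\label{rectifiable}
Under the assumptions of Theorem~\ref{main}, if $\lm^m(P_\la(E))=0$ for almost all $\la$, then $E$ is purely $m$-unrectifiable.
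\end{lemma}

\begin{proof}
Otherwise $E$ contains a bi-Lipschitz copy of a compact set $A\subset\R^m$ of positive measure \cite{K}, and we may assume that $E=A$. Restrict $\la$ to a small ball. By Rademacher's theorem, at almost every density point $x$ of $A$ the derivative $L_\la=DP_\la(x)$ exists for a countable dense set of $\la$. The difference quotients $F_{y,x}/|y-x|$ are uniformly Lipschitz in $\la$. Hence $L_\la$ exists for all $\la$, and for every unit vector $v$ the map $\la\mapsto L_\la v$ is a uniform limit of such quotients. By (1) it does not vanish identically on any ball.

By the area formula and Fubini's theorem we can choose $x$ so that $L_\la$ is singular for almost all, hence all, $\la$. For $m=1$ this is a contradiction. For $m\ge2$, choose $\la_0$ where the rank is maximal, and unit vectors $v\in\ker L_{\la_0}$ and $e\perp L_{\la_0}(\R^m)$. The image of $L_\la$ varies continuously near $\la_0$, so $|e\cdot L_\la v|\le\frac c2|L_\la v|$ on a small ball $B$ centred at $\la_0$. But passing to the limit in (3) shows that $L_\la v$ takes the value $c\sup_B|L_\la v|\,e$ in $B$.
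\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $E$ is purely $m$-unrectifiable, but that $\lm^m(P_\la(E))>0$ for a non-negligible set of $\la$. We may assume that $E$ is compact and that $\Lambda$ is a small ball. After subtracting $P_\la(x_0)$ for a fixed $x_0$, the map $P$ is Lipschitz on $\Lambda\times E$. In particular,
\begin{equation}\label{area}
\lm^m(P_\la(Z))\lesssim\mu(Z)\quad\text{for }Z\subset E.
\end{equation}

For each $\la$, almost every point of $\R^m$ has finitely many preimages \cite[2.10.11]{F}, and the maximal function of $(P_\la)_*\mu$ is finite almost everywhere. A point of a finite fibre is isolated by a ball from a fixed countable family. We replace $E$ by its intersection with a suitable such ball. Then, by \eqref{area} and Fubini's theorem, the Borel set of $N$-good pairs has positive $\lm^l\times\mu$-measure for some $N$. Let $G$ be a compact subset of it of positive measure. We write $G_x\subset\Lambda$ and $G_\la\subset E$ for the sections.

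By \eqref{good}, the measure $(P_\la)_*(\mu|_{G_\la})$ is absolutely continuous. The theorems of Lebesgue, Fubini and Egorov now give, successively, compact sets $G''\subset G'\subset G$ of positive measure, a point $\la_0$, and a set $A\subset E$ with $\mu(A)>0$, such that
\begin{itemize}
\item[(i)] $\la$ is a density point of $G_x$, uniformly in $(\la,x)\in G'$;
\item[(ii)] $P_\la(x)$ is a density point of $P_\la(G'_\la)$, uniformly in $(\la,x)\in G''$;
\item[(iii)] $\la_0$ is a density point of $G''_x$, uniformly in $x\in A$.
\end{itemize}
Fix a small $a\in(0,1/2)$, to be specified below. Let $B=B(\la_0,h)$, where $h$ will tend to $0$, and let
\[
E_B:=\{y\in E\mid G'_y\cap B\ne\emptyset\}\supset A.
\]

We now select an almost farthest point in a cone, as in \cite[Lemma 15.14]{Ma}, but using the metric $\rho_B$. Since $A$ is not rectifiable, $P_{\la_0}|_A$ has no Lipschitz inverse. So for some $x\in A$ the set
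\[
X:=\{y\in E_B\mid\min_B|F_{x,y}|<a\rho_B(x,y)\}
\]
is non-empty. Put $r:=\sup_{y\in X}\rho_B(x,y)$ and choose $x^*\in X$ with $\rho_B(x,x^*)>r/2$. Every $F_{x,y}$ oscillates by $O(h)$ on $B$, so $0<r\lesssim h$. The definition of $r$ gives
\begin{equation}\label{slow}
y\in E_B,\ \min_B|F_{x,y}|\le r\quad\Longrightarrow\quad\rho_B(x,y)\le r/a.
\end{equation}
By (iii) and (2), for small $h$ there are $\la_1,\la_2\in G''_x\cap B$ with
\[
|F_{x,x^*}(\la_1)|<2ar\quad\text{and}\quad|F_{x,x^*}(\la_2)|>r/3.
\]
We claim that there is a set $Z$ with $\mu(Z)\gtrsim r^m$ such that every $y\in Z$ satisfies $\rho_B(x,y)\le r/a$ and $\kappa$-crosses $x$ or $x^*$. Here $\kappa>0$ and the implicit constant are independent of $h$.

Suppose first that the family is open. Let
\[
Z:=\{y\in G'_{\la_1}\mid|F_{x,y}(\la_1)|\le ar\}.
\]
Then $\mu(Z)\gtrsim(ar)^m$ by (ii) and \eqref{area}, and \eqref{slow} applies. Given $y\in Z$, there is $x'\in\{x,x^*\}$ with $\rho_B(x',y)\ge r/4$, while $|F_{x',y}(\la_1)|\le3ar$. The ball $B_1=B(\la_1,h)\subset2B$ satisfies $\rho_B\le\rho_{2B_1}\lesssim\rho_{B_1}$. If $a$ is small, (3) applied to $B_1$ shows that $y$ $c$-crosses $x'$.

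Suppose next that $m=1$ and, say, $P_{\la_2}(x^*)>P_{\la_2}(x)$. Let
\[
Z:=\{y\in G'_{\la_2}\mid r/9\le F_{y,x}(\la_2)\le2r/9,\ |F_{y,x}(\la_1)|\ge3ar\}.
\]
By (ii) and \eqref{area}, the first condition defines a set of measure $\gtrsim r$, with a constant independent of $a$. By \eqref{good}, the second removes measure at most $3Nar$. Thus $\mu(Z)\gtrsim r$ if $a$ is small, and again \eqref{slow} applies. For $y\in Z$, the point $P_\la(y)$ lies between $P_\la(x)$ and $P_\la(x^*)$ when $\la=\la_2$, but not when $\la=\la_1$. More precisely, one of $F_{y,x}$ and $F_{y,x^*}$ has opposite signs at $\la_1$ and $\la_2$, with modulus at least $ar$ at both points. By (2) it keeps these signs on balls of radius $\gtrsim a^2h$ around them. Its zero set meets every segment joining the two balls, and so projects onto an $(l-1)$-ball of radius $\gtrsim a^2h$. This proves the claim.

Finally, apply Lemma~\ref{flux} to $x$ and $x^*$, with $R=2r/a$ and with $T=G_x$ and $T=G_{x^*}$, respectively. Both points lie in $E_B$, so (i) gives $\mu(Z)/r^m\to0$ as $h\to0$. This contradicts the claim.
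\end{proof}

\begin{proof}[Proof of Corollary~\ref{analytic}]
Necessity for $m=1$ is clear. For sufficiency, consider a connected chart of an analytic submanifold $S\subset U$. Near a point where its dimension is minimal, the common kernel of the maps $D(P_\la|_S)$ is an analytic distribution. It is zero, since otherwise an integral curve would be a forbidden arc. Thus the common kernel is trivial outside the zero set of a non-zero analytic function, and this zero set lies in countably many analytic hypersurfaces of $S$. By induction on $\dim S$, we may assume that $E$ lies in a small coordinate ball around a point $x_0$ where the common kernel is trivial.

Restrict $\la$ to a small ball. The analytic maps $\la\mapsto DP_\la(x_0)v$, $|v|=1$, are non-zero. By compactness their jets of some order $k$ are bounded away from zero, and the same then holds for the maps $F_{x,y}/|x-y|$. By Taylor's theorem, the maps
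\[
u\mapsto F_{x,y}(\la_0+hu)/\rho_B(x,y),\qquad|u|\le2,
\]
are $O(h)$-close in $C^1$ to polynomials $p$ of degree at most $k$ with $\sup_{|u|\le1}|p|=1$. This gives regularity.

In the holomorphic case, suppose that $p(0)=0$. In suitable unitary coordinates $p(\cdot,0)\not\equiv0$. By Rouch\'e's theorem, every holomorphic function near $p$ takes every small value, within the unit ball, on every line $\mathbb C\times\{u'\}$ with $|u'|$ small. These polynomials form a compact set, so (3) follows.
\end{proof}

\begin{remark}\label{example}
The family $P_t(a,b)=a+tb$ on $\R^2\times\R^2$ is regular. It describes lines in $\R^3$, that is, geodesics in the Klein model. Let $A\subset\R^2$ be a similar copy of the four-corner Cantor set whose first coordinate projection is $[0,1]$. The set $E=\{((x,y),(0,z))\mid(x,z)\in A,\ 0\le y\le1\}$ is purely $2$-unrectifiable and $\hm^2(E)<\infty$, but $\lm^2(P_t(E))\ge1$ for all $t$.
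\end{remark}

\section{Dynamics of the geodesic flow}\label{dynamics}

\subsection{M\"obius sets}

We first isolate the properties of limit sets that we need. All M\"obius maps below preserve orientation. Let $E\subset\R^d$ be compact and Ahlfors $s$-regular, $s>0$. Thus $\nu:=\hm^s|_E$ satisfies $\nu(B(x,r))\asymp r^s$ for $x\in E$ and $0<r<1$. Given an open ball $U$, let $\mathcal G$ be the set of M\"obius maps $g$ such that $g(U)$ is bounded and $g(E\cap U)=E\cap g(U)$.

\begin{definition}
We call $E$ a \emph{M\"obius set} if $U$ can be chosen so that
\begin{itemize}
\item[(a)] for all $x\in E$ and $0<r<1$ there is $g\in\mathcal G$ with $g(U)\subset B(x,r)$ and $|g'|\gtrsim r$ on $U$;
\item[(b)] $E\cap U$ lies in no $(d-1)$-sphere;
\item[(c)] the maps $g\in\mathcal G$ with $g(U)\subset U$ have no common fixed point in $\R^d\cup\{\infty\}$.
\end{itemize}
\end{definition}

\begin{remark}\label{finite}
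Suppose that $N$ M\"obius maps contract $\overline U$ onto disjoint balls in $U$, have no common fixed point, and have attracting fixed points which lie in no $(d-1)$-sphere. By the standard bounded distortion estimates their attractor is a M\"obius set. If their derivatives on $U$ lie in $[r_-,r_+]$, its dimension lies between $\log N/\log(1/r_-)$ and $\log N/\log(1/r_+)$. Perturbing systems of homotheties, we see that the dimensions of M\"obius sets are dense in $(0,d)$.
\end{remark}

\begin{lemma}\label{coding}
For every M\"obius set there are a closed ball $X$ centred in $E$ with $2X\subset U$, a number $\ep_0>0$, and countably many $g_i\in\mathcal G$ with the following properties. The $g_i$ have no common fixed point, $g_i(U)\subset X$, and $r_i:=\max_X|g_i'|\le1/2$. The balls $g_i(X)$ are disjoint and cover $\nu$-almost all of $X$, and $\sum r_i^{s-\ep_0}<\infty$.
\end{lemma}

\begin{proof}
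Choose $X$ so that the $t$-neighbourhood of $\partial X$ has measure $O(t)$; almost every radius will do. Use (a) to find $g_1,g_2$ mapping $U$ into small disjoint balls in $X$. They are loxodromic, with repelling fixed points outside $U$. If these points coincide, use (c) to replace $g_2$ by $g_2\circ f$, where $f$ does not fix that point. This is stage $0$.

Fix a large $R$, and let $y_n$ be the measure of the part of $X$ left uncovered by the balls $g_i(X)$ after stage $n$. At stage $n+1$ put $t=R^{-n-1}$. Consider the points of $E\cap X$ at distance more than $t$ from $\partial X$ and from the balls already chosen. Take a maximal $3t$-separated set of them, and apply (a) with $r=t$ at each of its points. The new balls have total measure at least a fixed fraction $c_0$ of the measure of the points considered, with $c_0$ independent of $R$.

If $g_i$ was chosen at stage $j\le n$, the $t$-neighbourhood of $\partial g_i(X)$ has measure $\lesssim R^{j-n-1}\nu(g_i(X))$. Hence, with $y_{-1}=\nu(X)$,
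\[
y_{n+1}\le(1-c_0)y_n+C\sum_{j=0}^nR^{j-n-1}y_{j-1}.
\]
For large $R$, induction gives $y_n\le y_{-1}(1-c_0/2)^n$. Since $r_i\asymp R^{-j}$ at stage $j$, the lemma follows.
\end{proof}

For a word $w=w_1\dots w_n$, put $g_w=g_{w_1}\circ\dots\circ g_{w_n}$ and $r_w=\max_X|g_w'|$. The pole $q_w=g_w^{-1}(\infty)$ lies outside $U$. Therefore the maps
\[
a_w(x):=\nabla\log|g_w'(x)|=-2(x-q_w)/|x-q_w|^2
\]
are uniformly bounded in $C^1(X)$. The derivative $Dg_w$ takes values in the group $\mathsf G:=\R_+\times SO(d)$, and
\begin{equation}\label{second}
Dg_w^{-1}\,\partial_eDg_w=Y(e,a_w),\quad\text{where } Y(e,a)z:=(a\cdot e)z+(a\cdot z)e-(e\cdot z)a.
\end{equation}
The matrices $Y(e,a)$ span the Lie algebra of $\mathsf G$.

By Lemma~\ref{coding}, the functions $\sum_{|w|=n}|g'_w|^s$ are uniformly Lipschitz and $\asymp1$ on $X$. A limit $\varphi$ of their Ces\`aro means satisfies $\sum_i|g_i'|^s\varphi\circ g_i=\varphi$. Normalize it so that $\mu:=\varphi\,\nu|_X$ is a probability measure, and put
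\[
p_w:=|g_w'|^s\,\frac{\varphi\circ g_w}{\varphi},\qquad
\mu_w:=\mu|_{g_w(X)}=(g_w)_*(p_w\mu),\qquad m_w:=\mu_w(X).
\]
Then $\sum_{|w|=n}p_w=1$, the functions $\log p_w$ are uniformly Lipschitz, and $p_w\asymp m_w\asymp r_w^s$. Also $\sum_{|u|=n}m_{uv}=m_v$ and $\sum_{r_i\le t}m_i\lesssim t^{\ep_0}$.

For $0<\rho<1$, let $W(\rho)$ be the set of words with $r_w\le\rho$ none of whose proper prefixes has this property. For $A\ge1$, splitting off the last letter gives
\begin{equation}\label{overshoot}
\sum_{w\in W(\rho),\ r_w<\rho/A}m_w\lesssim\sum_{r_u>\rho}m_u\Big(\frac{\rho}{Ar_u}\Big)^{\ep_0}\lesssim A^{-\ep_0},
\end{equation}
since $r_u$ decreases geometrically along every infinite word.

\begin{lemma}\label{spread}
Uniformly in $x\in X$, unit vectors $e$, words $w$ and large $\ell$,
\begin{gather*}
\int|e\cdot(x'-x)|^2\,d\mu_w(x')\gtrsim m_wr_w^2,\\
\sum_{|u|=|u'|=\ell}m_um_{u'}|e\cdot(a_u(x)-a_{u'}(x))|^2\gtrsim1.
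\end{gather*}
\end{lemma}

\begin{proof}
Up to translations, the maps $g_w/r_w$ form a precompact family of M\"obius maps. By (b), $\spt\mu\supset g_1(E\cap U)$ lies in no $(d-1)$-sphere. The first estimate follows by compactness.

Let $Q$ be the set of limits of poles $q_w$ with $|w|\to\infty$. Then $g_i^{-1}(Q)\subset Q$ for all $i$. Suppose that $Q$ lies in a $(d-1)$-sphere. The smallest sphere or point $S$ containing $Q$ is invariant under all $g_i$, so it is not a point. It therefore contains the attracting fixed point of $g_1$ and all images of this point under the $g_w$. Hence $S\supset\spt\mu$, which is impossible.

For each $x$, the map $q\mapsto-2(x-q)/|x-q|^2$ preserves spheres, so the image of $Q$ lies in no hyperplane. By compactness there are finitely many words $v_j$, as long as we like, such that $\max_{j,k}|e\cdot(a_{v_j}(x)-a_{v_k}(x))|\gtrsim1$ for all $x$ and $e$. The chain rule gives $|a_{uv}-a_v|\lesssim r_v$. Summing over the words which end in some $v_j$ proves the second estimate.
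\end{proof}

\subsection{Equidistribution of the derivatives}

Let $\pi$ be an irreducible unitary representation of $\mathsf G$, and let $b$ be the norm of its derivative $d\pi$. For functions $f$ on $X$ with values in the space of $\pi$, define
\[
\mathcal T^nf(x):=\sum_{|u|=n}p_u(x)\,\pi(Dg_u(x))^{-1}f(g_u(x)).
\]
These are the powers of an operator of norm at most $1$ on $L^2(\mu)$ and for the supremum norm. Put $\|f\|_{\Lip}=\|f\|_\infty+\Lip f$. The next lemma is a weak estimate of Dolgopyat type \cite{D}. For convex cocompact groups exponential mixing is known \cite{SW}, but we also need semigroups, and so we give a direct proof.

\begin{lemma}\label{gap}
For every $b_0>0$ there is $c>0$ such that, whenever $b\ge b_0$,
\[
\|\mathcal T^nf\|_\infty\lesssim b\,e^{-c\sqrt n}\|f\|_{\Lip}.
\]
\end{lemma}

\begin{proof}
The distortion estimates above give
\begin{align}
\Lip(\mathcal T^nf)&\lesssim 2^{-n}\Lip f+b\|f\|_\infty,\label{LY}\\
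\|\mathcal T^nf\|_\infty&\lesssim 2^{-n}\Lip f+\|f\|_2.\label{sup}
\end{align}
Let $\ell$ be large, $F=\mathcal T^\ell f$ and $\eta=2^{-\ell}\Lip f$. For $|u|=\ell$ set
\[
\Delta_u(x):=|F(x)-\pi(Dg_u(x))^{-1}f(g_u(x))|.
\]
Then $\int\sum_up_u\Delta_u^2\,d\mu=\|f\|_2^2-\|F\|_2^2=:V$.

Let $\kappa$ be small and $|x-x'|\lesssim\kappa/b$. The vector $F(x')$ differs from $\pi(Dg_u(x')^{-1}Dg_u(x))F(x)$ by at most $\Delta_u(x)+\Delta_u(x')+O(\eta)$. By \eqref{second}, the latter vector equals
\[
F(x)-d\pi\big(Y(x'-x,a_u(x))\big)F(x)+O(\kappa^2|F(x)|).
\]
Comparing two words $u$ and $u'$, we obtain
\begin{multline*}
\big|d\pi\big(Y(x'-x,a_u(x)-a_{u'}(x))\big)F(x)\big|\\
\lesssim\Delta_u(x)+\Delta_u(x')+\Delta_{u'}(x)+\Delta_{u'}(x')+\eta+\kappa^2|F(x)|.
\end{multline*}
Square this, sum with the weights $m_um_{u'}$, and integrate with respect to $\sum_wm_w^{-1}\mu_w\times\mu_w$. Here $w$ runs over the words in $W(\kappa/b)$ with $r_w\ge\kappa/(Ab)$. Let $X'$ be the union of the corresponding balls $g_w(X)$.

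Since the Casimir operator of $\pi$ is scalar, $\sum_{i,j}|d\pi(Y(e_i,e_j))v|^2\gtrsim b^2|v|^2$ for the standard basis $(e_i)$ and every $v$. Applying both estimates of Lemma~\ref{spread} to the left-hand side, we get
\[
\kappa^2A^{-2}\int_{X'}|F|^2\,d\mu\lesssim V+\eta^2+\kappa^4\int_{X'}|F|^2\,d\mu.
\]
By \eqref{overshoot} and \eqref{sup} we can fix $A$, independently of $\kappa$, so that the integral of $|F|^2$ over $X\setminus X'$ is at most $\frac12\|f\|_2^2+\eta^2$. Taking $\kappa$ small then gives $\|F\|_2^2\le\frac12\|f\|_2^2+C(V+\eta^2)$. Thus, for a constant $\theta<1$,
\[
\|\mathcal T^\ell f\|_2^2\le\theta\|f\|_2^2+4^{-\ell}(\Lip f)^2.
\]
Take $\ell=\lfloor\sqrt n\rfloor$, iterate this $\ell-1$ times using \eqref{LY}, and finish with \eqref{sup}.
\end{proof}

Let $H$ be the compact group $\mathsf G/\{e^jI\mid j\in\mathbb Z\}$. For Lipschitz functions $\chi$ on $X$ and $\Phi$ on $H$ we have, with a new $c>0$,
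\begin{equation}\label{equi}
\Big|\sum_{|u|=n}p_u(x)\chi(g_u(x))\Big(\Phi(Dg_u(x))-\int_H\Phi\Big)\Big|
\lesssim e^{-c\sqrt n}\|\chi\|_{\Lip}\|\Phi\|_{\Lip}.
\end{equation}
Indeed, Lemma~\ref{gap} and the Peter-Weyl expansion give this with some $C^k$-norm of $\Phi$. It remains to mollify $\Phi$ at the scale $e^{-c\sqrt n/(k+1)}$.

The next lemma converts \eqref{equi} into Fourier decay in the mean, with an almost optimal exponent. Fix $0<\ep<1$. For a large integer $k$ put
\[
K=\exp(k^{1/4}),\qquad\rho=2^{-k}K.
\]
Let $W_k$ be the set of words in $W(\rho)$ all of whose letters satisfy $r_i\ge K^{-\ep}$. The other words of $W(\rho)$ have total mass $O(kK^{-\ep\ep_0})$. For $w\in W_k$ we have $r_w\gtrsim K^{-\ep}\rho$ and $k^{3/4}\lesssim|w|\le k$. Let $x_w$ be the image of the centre of $X$ under $g_w$.

\begin{lemma}\label{fourier}
If $Q$ is a cube of side $K^{-2}$ and $|\xi|\asymp2^k$, then
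\[
\sum_{w\in W_k,\ x_w\in Q}m_w^{-1}|\widehat{\mu_w}(\xi)|^2\lesssim kK^{-(1-\ep)s}\big(\mu(5Q)+\lm^d(Q)\big).
\]
\end{lemma}

\begin{proof}
Write $w=uv$ with $|v|=\lceil(d+1)\log_2K\rceil$. Let $\sigma_v$ be the image of $\mu_v/m_v$ under $y\mapsto(y-x_v)/r_v$. These measures have uniformly bounded supports and satisfy $\sigma_v(B(y,t))\lesssim t^s$. Therefore
\begin{equation}\label{frostman}
\int_{|\zeta|\le t}|\widehat{\sigma_v}(\zeta)|^2\,d\zeta\lesssim t^{d-s}.
\end{equation}
On $g_v(X)$ the weight $p_u$ is constant up to a factor $1+O(r_v)$, and $g_u$ is affine up to an error $O(r_ur_v^2)$. Hence
\[
m_w^{-1}|\widehat{\mu_w}(\xi)|=|\widehat{\sigma_v}(r_vDg_u(x_v)^T\xi)|+O(K^{-d}).
\]
The argument of $\widehat{\sigma_v}$ lies in an annulus $K^{1-\ep}\lesssim|\zeta|\lesssim K$. Let $\beta$ be a smooth cutoff equal to $1$ on this annulus and supported in a comparable one, and define
\[
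\Phi_v(S):=K^{-2d}+\sum_{j\in\mathbb Z}\big(\beta|\widehat{\sigma_v}|^2\big)(e^jr_vS^T\xi).
\]
This is a function on $H$ with $\|\Phi_v\|_{\Lip}\lesssim K$. Haar measure on $\mathsf G$ corresponds to $|\zeta|^{-d}d\zeta$, so \eqref{frostman} gives $\int_H\Phi_v\lesssim K^{-(1-\ep)s}$.

Choose $1_Q\le\chi\le1_{3Q}$ with $\Lip\chi\lesssim K^2$. The words with $|u|=n$ contribute at most a constant times
\[
\sum_vm_v\sum_{|u|=n}p_u(x_v)\chi(g_u(x_v))\Phi_v(Dg_u(x_v))
\lesssim K^{-(1-\ep)s}\mu(5Q)+K^3e^{-c\sqrt n},
\]
by \eqref{equi}. Since $n\gtrsim k^{3/4}$, the last term decays faster than any power of $K$. There are at most $k$ values of $n$.
\end{proof}

\subsection{Images of products}

\begin{proposition}\label{products}
Let $E_j\subset\R^{d_j}$, $1\le j\le q$, be M\"obius sets of dimensions $s_j$, with measures $\nu_j$. Put $E=\prod E_j$, $\nu=\prod\nu_j$, $s=\sum s_j$ and $n=\sum d_j$. Let $V\subset\R^n$ be open, let $P:V\to\R^m$, and let $\sigma=P_*(\nu|_V)$.
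\begin{itemize}
\item[(1)] Suppose that $P$ is $C^2$ and that each partial derivative $D_jP:\R^{d_j}\to\R^m$ is everywhere onto. If $s>m$, then $\sigma$ is absolutely continuous. If $s\le m$, then $\sigma$ vanishes on sets of dimension less than $s$.
\item[(2)] Suppose that $P$ is $C^1$ and $m<n$. Then for $\nu$-almost all $x\in V$,
\[
\limsup_{r\to0}r^{-s}\sigma(B(P(x),r))=\infty.
\]
\end{itemize}
\end{proposition}

\begin{proof}[Proof of (1)]
Let $s>m$, and choose $\ep$ with $(1-\ep)s>m$. By (a) and the density theorem, $\nu$-almost all of $V$ is covered by countably many products $\prod f_j(X_j)\subset V$ with $f_j\in\mathcal G_j$. Composing $P$ with these maps, we may replace $\nu|_V$ by the product of the measures $\mu$ on $\prod X_j$.

Let $\psi_k(y)=2^{km}\psi(2^ky)$ be Littlewood-Paley kernels, with $\widehat\psi$ smooth and supported in an annulus. It suffices to prove that $\sum_k\|\psi_k*\sigma\|_1<\infty$.

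Partition each $\R^{d_j}$ into cubes of side $K^{-2}$. For each product $Q$ of such cubes meeting $\prod X_j$, let $L_Q$ be the derivative of $P$ at a point of the intersection. For a $q$-tuple $\mathbf w$ of words from the sets $W_k$, define $\mu_{\mathbf w}$, $m_{\mathbf w}$ and $x_{\mathbf w}$ as products. If $x_{\mathbf w}\in Q$, let $\sigma_{\mathbf w}$ be the image of $\mu_{\mathbf w}/m_{\mathbf w}$ under
\[
x\mapsto P(x_{\mathbf w})+L_Q(x-x_{\mathbf w}).
\]
This map differs from $P$ by $O(\rho K^{-2})=O(2^{-k}K^{-1})$ on $\spt\mu_{\mathbf w}$, and $\sigma_{\mathbf w}$ lives on a ball of radius $O(\rho)$. The decay of $\psi$ and the Cauchy-Schwarz inequality give, for some $c>0$,
\[
\|\psi_k*\sigma\|_1\lesssim kK^{-c}+\Big(\rho^m\sum_{\mathbf w}m_{\mathbf w}\|\psi_k*\sigma_{\mathbf w}\|_2^2\Big)^{1/2}.
\]
For fixed $Q$ and $|\eta|\asymp2^k$, the sum $\sum_{x_{\mathbf w}\in Q}m_{\mathbf w}|\widehat{\sigma_{\mathbf w}}(\eta)|^2$ is a product of $q$ sums as in Lemma~\ref{fourier}. The frequencies are the components of $L_Q^T\eta$, which have size $\asymp2^k$ by surjectivity. Summing over $Q$ and using Plancherel's theorem, we find
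\[
\|\psi_k*\sigma\|_1\lesssim kK^{-c}+\big(k^qK^{m-(1-\ep)s}\big)^{1/2}.
\]
This is summable in $k$.

Now let $s\le m$, and suppose that $A$ is a Borel set with $\dimH A<s$ and $\sigma(A)>0$. By Remark~\ref{finite} there is a M\"obius set $Z\subset\R^m$ with $m-s<\dimH Z<m-\dimH A$. The case already proved, applied to $(x,z)\mapsto P(x)+z$, gives $\lm^m(A+Z)>0$. But $Z$ is Ahlfors regular, so $\dimH(A\times Z)=\dimH A+\dimH Z<m$, a contradiction.
\end{proof}

\begin{proof}[Proof of (2)]
In the $j$th factor, let $x_j^*$ be the attracting fixed point of $g_1$ and put $A_j=Dg_1(x_j^*)$. Let $G_j^*$ be the M\"obius map with $G_j^*(x_j^*)=0$, $DG_j^*(x_j^*)=I$ and $G_j^*\circ g_1=A_jG_j^*$. Let $E_j^0$ be the support of the measure $\mu$ of this factor, and set $E_j^*=G_j^*(E_j^0)$ and $E^*=\prod E_j^*$. If $G$ is a M\"obius map with no pole in $X_j$, then on $X_j$
\begin{equation}\label{linear}
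G\circ g_u\circ g_1^k=\text{const}+D(G\circ g_u)(x_j^*)A_j^kG_j^*+O(r_u\|A_j\|^{2k}).
\end{equation}

For compact sets write $Z'\preceq Z$ if, for every $\ep>0$, the set $Z'$ lies in the $\ep$-neighbourhood of some $tZ+z$ with $t>0$. This relation is transitive. We first show that, for all $S=(S_j)\in\prod\mathsf G_j$ and all M\"obius maps $G_j$ with no pole in $X_j$,
\begin{equation}\label{tangent}
SE^*\preceq\prod G_j(E_j^0).
\end{equation}
Use \eqref{linear} with $u$ empty and with exponents $k_j\to\infty$ for which the norms $\|A_j\|^{k_j}$ are comparable. Passing to a subsequence gives \eqref{tangent} for one $S$. Since we may then change one factor at a time, it remains to prove that $(S_1',S_2,\dots,S_q)E^*\preceq SE^*$ for all $S$ and $S_1'$.

Write $A_j=e^{-\tau_j}O_j$. Let $\alpha$ run over the numbers $2\pi/\tau_j$ and $\beta/\tau_j$, where $e^{i\beta}$, $|\beta|\le\pi$, runs over the eigenvalues of $O_j$. If $\tau$ is large and all $e^{i\alpha\tau}$ are close to $1$, then for each $j$ some $e^\tau A_j^{k_j}$ is close to $I$. As $A_jE_j^*\subset E_j^*$, the set $S_jE_j^*$ then lies in a small neighbourhood of $e^\tau S_jE_j^*$.

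Consider the homomorphism $e^{-\tau}O\mapsto((e^{i\alpha\tau})_\alpha,O)$ on $\mathsf G_1$. The closure of its image is a compact group, whose non-trivial irreducible representations pull back to non-trivial irreducible representations of $\mathsf G_1$. Put $G=S_1G_1^*$ and apply Lemma~\ref{gap} to the functions $f=\pi(DG)^{-1}v$. By Weyl's criterion, the images of $D(G\circ g_u)(x_1^*)$ become dense in the compact group as $|u|\to\infty$. So, having fixed a large $k$, we can find $u$ and $\tau$ as above for which $e^\tau D(G\circ g_u)(x_1^*)A_1^k$ is close to $S_1'$. By \eqref{linear}, a translate of $S_1'E_1^*$ lies in a small neighbourhood of $e^\tau S_1E_1^*$. This proves \eqref{tangent}.

Next fix a linear map $L:\R^n\to\R^m$. Call a finite set $Z$ \emph{clustered} if $\diam L(Z)$ is less than the smallest distance between its points. This is an open condition, invariant under homotheties. We claim that for every $N\ge2$ some $SE^*$ contains a clustered set of $N$ points.

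Fix $z\in\ker L\setminus\{0\}$ and $x,\bar x\in E^*$ with $x_j\ne\bar x_j$ for all $j$. If $d_j=1$, arrange that $(\bar x_j-x_j)z_j\ge0$. For $y\in E^*$ near $x$, define $y'\in E^*$ by $y'_j=\bar x_j$ if $z_j\ne0$, and $y'_j=y_j$ otherwise. Choose $S(y)$, continuous in $y$, with $S(y)(y'-y)=z$. Then $S(y)\{y,y'\}$ is clustered, which settles $N=2$.

Suppose that $Z$ is a clustered set of $N$ points in some $SE^*$. Every neighbourhood of $x$ contains a product $\prod G_j^*g_{w_j}(E_j^0)\subset E^*$. By \eqref{tangent} there are therefore $N$-point sets $Z_i\subset E^*$, shrinking to $x$, such that homothetic copies of $S(x)Z_i$ converge to $Z$. Pick $y_i\in Z_i$. For large $i$ the set $S(y_i)Z_i$ is clustered. Adding the point $S(y_i)y_i'$ changes neither its image under $L$ nor its smallest distance. The claim follows by induction.

Finally, suppose that (2) fails. Then there are $C_0$ and a set $F\subset E\cap V$ with $\nu(F)>0$ such that $\sigma(B(P(x),r))\le C_0r^s$ for all $x\in F$ and $r>0$. Let $x_0$ be a density point of $F$ and put $L=DP(x_0)$. By (a) and compactness, there are $r_i\to0$ such that subsets of $(E-x_0)/r_i$ converge to a product $\prod G_j(E_j^0)$. By the claim and \eqref{tangent}, this product contains a clustered set of $N$ points, with smallest distance $t$, say.

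Since $E$ is Ahlfors regular and $x_0$ is a density point, these $N$ points are limits of points of $(F-x_0)/r_i$. For large $i$ we thus find $N$ points of $F$, at mutual distances at least $tr_i/2$, whose images lie within $2tr_i$ of each other. Hence $N(tr_i)^s\lesssim C_0(tr_i)^s$, with a constant independent of $N$. This is false for large $N$.
\end{proof}

\subsection{Proof of Theorem \ref{geodesics}}

We use the upper half-space model with base point $o=(0,1)$. Passing to a double cover, we assume that $\Gamma$ preserves orientation. For compact $M$ there is nothing to prove, so $M$ is taken to be non-compact. If $\Gamma$ is convex cocompact we may then assume that $\infty\notin\Omega$. In this case $\Omega$ is Ahlfors $\delta$-regular and the Patterson measure is equivalent to $\hm^\delta|_\Omega$ \cite{S}. The second part of the next lemma adapts a construction of Bishop and Jones \cite{BJ}.

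\begin{lemma}\label{limitsets}
If $\Gamma$ is convex cocompact, then $\Omega$ is a M\"obius set. For general $\Gamma$ and every $s<\delta$, there is a M\"obius set $E$ with $\dimH E>s$ such that all geodesics with both endpoints in $E$ are bounded in $M$.
\end{lemma}

\begin{proof}
Let $U$ be an open ball centred in $\Omega$ with $\Omega\not\subset\overline U$. Recall that the pairs of fixed points of loxodromic elements are dense in $\Omega\times\Omega$. Thus $\Gamma$ moves any finite subset of $\Omega$ into $U$, which gives (b). Also, $\Gamma$ contains elements which contract $\overline U$ into any given neighbourhood of a limit point, with repelling fixed point near any given point of $\Omega\setminus\overline U$. This gives (c).

Let $\Gamma$ be convex cocompact, $x\in\Omega$ and $0<r<1$. Some $\gamma(o)$ is at bounded distance from $(x,r)$, so $\gamma=x+rk$ with $k$ in a compact set of M\"obius maps. Hence $\gamma^{-1}(B(x,r))$ contains a ball of fixed radius centred in $\Omega$. That ball contains $\gamma'(\overline U)$ for some $\gamma'$ in a fixed finite subset of $\Gamma$, and $g=\gamma\gamma'$ satisfies (a).

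For general $\Gamma$, first choose finitely many elements as in Remark~\ref{finite} whose images of $\overline U$ miss a small closed ball $B\subset U$ centred in $\Omega$. Let $f_1,f_2$ be two of them. Choose $h_1,h_2\in\Gamma$ such that the interiors of $h_1^{-1}(B)$ and $h_2^{-1}(B)$ cover the sphere.

Let $s<s'<\delta$. There are arbitrarily large $t$ such that at least $e^{s't}$ elements $\gamma$ satisfy $t\le\dist(o,\gamma(o))<t+1$. The spherical derivative of such a $\gamma$ is $\asymp e^{-t}$ outside a ball of any fixed radius around one point, and hence on $f_j(\overline U)$ for some $j$. So, for some $i$, the element $g=h_i\gamma f_j$ maps $\overline U$ into $B$ with $|g'|\asymp e^{-t}$. For $y\in g(\overline U)$, the point $g(o)$ is at bounded distance from $(y,e^{-t})$. By discreteness, each of the balls $g(\overline U)$ meets boundedly many others, and we can select $\gtrsim e^{s't}$ disjoint ones.

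Add these maps to the initial ones. By Remark~\ref{finite} the attractor $E$ is a M\"obius set, and the new maps alone give $\dimH E>s$ when $t$ is large. If $y\in E$ and $w$ runs over the prefixes of its code, then $g_w(o)$ stays at bounded distance from $(y,\diam g_w(U))$. Hence the vertical ray ending at $y$ is bounded in $M$, and so is every ray asymptotic to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geodesics}]
For $\xi,\eta\in\R^d$ and $0<2h<|\xi-\eta|$, let
\[
P_h(\xi,\eta):=\frac{\xi+\eta}2+\kappa\,\frac{\xi-\eta}2,\qquad\kappa:=\sqrt{1-4h^2/|\xi-\eta|^2}.
\]
The geodesic with endpoints $\xi$ and $\eta$ consists of its highest point and the points $(P_h(\xi,\eta),h)$ and $(P_h(\eta,\xi),h)$. The eigenvalues of $D_\xi P_h$ and $D_\eta P_h$ are among the non-zero numbers $(1\pm\kappa)/2$ and $(1\pm1/\kappa)/2$. So Proposition~\ref{products} applies to every $P_h$.

Let $E\subset\R^d$ be a M\"obius set of dimension $s$, and let $J(E)$ be the union of the geodesics with both endpoints in $E$. If $2s>d$, the slices of $J(E)$ at all small heights have positive measure, and $J(E)$ has positive volume. If $2s\le d$, these slices have dimension at least $2s$, and $\dimH J(E)\ge1+2s$ by \cite[Theorem 7.7]{Ma}. Together with Lemma~\ref{limitsets}, this proves the first statement of the theorem and the lower bound for the dimension in the second.

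It remains to show that $\hm^{1+2\delta}(C(M))=0$. Suppose first that $\Gamma$ is convex cocompact, so that $C(M)$ is the image of $J(\Omega)$. The highest points form a set of dimension at most $2\delta$. Restrict the map $(\xi,\eta,h)\mapsto(P_h(\xi,\eta),h)$ to a relatively compact open box in its domain, where it is Lipschitz, and let $\sigma$ be the image of $\nu\times\nu\times\lm^1$. By Proposition~\ref{products}(2) and the Lipschitz dependence on $h$, the upper $(1+2\delta)$-density of $\sigma$ is infinite at the image of almost every $(\xi,\eta,h)$. The points of infinite upper density form an $\hm^{1+2\delta}$-null set \cite[Theorem 6.9]{Ma}. The exceptional triples are $\hm^{1+2\delta}$-null by Ahlfors regularity, and so is their image. Countably many boxes cover the domain, and this case is proved.

Suppose now that $\Gamma$ is not convex cocompact. Let $\Omega_R$ be the set of endpoints of the rays from $o$ which stay within distance $R$ of $\Gamma(o)$. Every bounded geodesic lifts to one with both endpoints in some $\Omega_R$, $R\in\mathbb N$. It therefore suffices to show that the upper box dimension of $\Omega_R$ is less than $\delta$.

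Let $D_R\subset T^1M$ be the compact set of vectors whose forward rays stay within distance $R$ of the image of $o$. An $e^{-t}$-separated subset of $\Omega_R$ gives orbits in $D_R$ which are separated by a fixed amount by time $t+O(1)$. So the upper box dimension is at most the topological entropy of the geodesic flow on $D_R$. The flow is expansive on compact invariant sets, so this entropy is attained by an invariant probability measure on $D_R$. By the theorem of Otal and Peign\'e \cite{OP}, every invariant probability measure has entropy at most $\delta$, and equality holds only for the normalized Bowen-Margulis-Patterson-Sullivan measure, when that is finite. The support of that measure consists of all vectors with both endpoints in $\Omega$, and it is not compact. Hence the entropy on $D_R$ is less than $\delta$.
\end{proof}

In the coordinates given by the two endpoints and arc length, the Bowen-Margulis-Patterson-Sullivan measure of a convex cocompact group is equivalent to $\nu\times\nu\times\lm^1$. Applying Proposition~\ref{products}(1) to the maps $P_h$, we also obtain the following.

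\begin{corollary}
If $\Gamma$ is convex cocompact, the projection of the Bowen-Margulis-Patterson-Sullivan measure to $M$ is absolutely continuous when $\delta>d/2$, and its support has zero volume when $\delta\le d/2$.
\end{corollary}

\end{document}
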